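# An Approximation Scheme for Ising Spin Glasses on Arbitrary Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Incremental approximate message passing (IAMP) finds near-optimal configurations of the Sherrington–Kirkpatrick (SK) model, whose graph is complete and whose couplings have equal variances. We show that neither property is needed. Let an adversary choose any graph and any edge weights, and give each edge an independent random sign. For every $\varepsilon>0$, an algorithm with near-linear work attains $1-\varepsilon$ times the optimum in expectation, up to an additive error of $C_\varepsilon$ times the sum over vertices of the largest incident weight. The guarantee is therefore purely relative on every unweighted graph of sufficiently large constant minimum degree. The same holds for the advantage over a random assignment in every Boolean 2-CSP with random negations, including Max-2-SAT. We use no assumption on replica symmetry breaking and no oracle for an order parameter. The main ingredient is a curvature inequality for the Parisi diffusion that excludes overlap gaps for all variance matrices at once.

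## 1. Introduction

### 1.1 Motivation

Montanari [Mon] and El Alaoui, Montanari and Sellke [AMS] showed that IAMP approximates the maximum SK energy when the Parisi order parameter has no gap in its support. Lopatto [Lop] and H.-B. Chen [Che] have since proved that there is no gap. Herman, Chakrabarti, Kim and Ozgul [HCKO] made the work polynomial in the inverse accuracy.

In the SK model all spins are statistically alike, so one diffusion describes them all. On a general graph each vertex needs its own diffusion, and there is no limiting model. The matrix of variances is also typically indefinite, so Guerra's interpolation does not bound the optimum. With worst-case signs, every constant-factor approximation is quasi-NP-hard [ABHKS].

> ***Question 1.** Do random signs alone make near-optimal spin configurations easy to find, whatever the graph and the weights?*

### 1.2 Main results

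The answer is yes whenever no single edge dominates a vertex.

**Theorem 1.1** (Informal version of Theorem 3.1). *For every $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following property. Let $H(\sigma)=\sum_{ij\in E}\pm w_{ij}\sigma_i\sigma_j$ on any graph with $N$ vertices, with arbitrary weights and independent uniform signs. An algorithm with work $C_\varepsilon(|E|+N\log N)$ returns $\sigma\in\{-1,1\}^N$ satisfying*
$$\mathbb EH(\sigma)\ge(1-\varepsilon)\,\mathbb E\max H-C_\varepsilon\sum_i\max_j|w_{ij}|.$$

The graph may be sparse, have many short cycles, and have degrees of very different orders. We do not prove that $C_\varepsilon$ is polynomial in $1/\varepsilon$, so on the complete graph the quantitative bounds of [HCKO] remain stronger.

**Technical contributions.** For SK, it suffices to know that the slope of the self-consistency function has no interior maximum [Lop]. This property is not preserved when different vertices are coupled. We prove a quantitative differential inequality for the slope (Proposition 6.1) and convert it into a statement that survives coupling through any symmetric nonnegative matrix (Lemmas 6.2 and 7.2).

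We compute one order parameter per vertex with linear work (Lemma 7.1). These parameters determine both the algorithm and a matching upper bound on the optimum of the given finite graph (Lemma 8.2).

### 1.3 Related work

IAMP has been extended to external fields [Sel], to locally treelike regular graphs of large degree [AMS2], and to spherical models with finitely many species [HS]. The limiting free energy of nonconvex Ising models with finitely many species was identified by Chen, Issa and Mourrat [CIM], and with external fields by Boursier and Mourrat [BM]. For other geometries, free energies have been studied at high temperature [Hac] and for the Edwards–Anderson model in large dimension [EA]. None of these works gives an approximation scheme on general graphs.

Pair interactions are essential to our local approach: local algorithms are suboptimal for 4-spin interactions on sparse random hypergraphs [CGPR].

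We borrow several ideas. The shape inequalities of Lemma 5.2, and a covariance identity equivalent to (6.3), are due to Lopatto [Lop]. The convexity in Lemma 5.1 comes from [CIM]. Our upper bound adapts Mourrat's contact-point method [Mou]. The two phases of the algorithm follow [Sel], the reconstruction of a Brownian path from a few fields follows [HCKO], and the tree expansion follows [BLM]. We include proofs of the versions we need.

## 2. Model and assumptions

Fix a simple graph on $N$ vertices with edge set $E$. Each edge has real coefficients $w_{ij}=w_{ji}$, $v_{ij}$ and $v_{ji}$. Let $\xi_{ij}$ be independent uniform signs indexed by *ordered* adjacent pairs. Define
$$H(\sigma)=\sum_{ij\in E}J_{ij}\sigma_i\sigma_j+\sum_i\mathfrak b_i\sigma_i,\qquad J_{ij}=w_{ij}\xi_{ij}\xi_{ji},\qquad \mathfrak b_i=\sum_jv_{ij}\xi_{ij},\tag{2.1}$$
and $\mathrm{OPT}=\max_{\sigma\in\{-1,1\}^N}H(\sigma)$.

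The case $v=0$ is the spin glass of Theorem 1.1. In general, (2.1) is the Fourier expansion of a sum of arbitrary two-variable constraints with randomly negated literals, minus its average over $\sigma$. Put
$$d_i=\sum_j(w_{ij}^2+v_{ij}^2),\qquad \kappa_i=\max_j(|w_{ij}|+|v_{ij}|),\qquad W=\sum_i\sqrt{d_i}.$$

The algorithm receives the coefficients and the signs. *Work* counts real arithmetic operations, comparisons, square roots, logarithms, integer rounding and Gaussian samples. Expectations include the algorithm's randomness. The letter $\mathsf K$ denotes universal constants.

## 3. The approximation guarantee

**Theorem 3.1.** *For every $0<\varepsilon<1$ there are a constant $C_\varepsilon$ and a randomized algorithm with work at most $C_\varepsilon(|E|+N\log N)$ such that, for every instance of (2.1),*
$$\mathbb E[\mathrm{OPT}-H(\sigma)]\le\varepsilon W+C_\varepsilon\sum_i\kappa_i .$$
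*Moreover, $W\le\mathsf K\,\mathbb E\,\mathrm{OPT}$.*

**Corollary 3.2.** *For all $\varepsilon,\alpha>0$ there is $\delta>0$ such that the algorithm, run at a suitable accuracy, satisfies $H(\sigma)\ge\mathrm{OPT}-\varepsilon\,\mathbb E\,\mathrm{OPT}$ with probability at least $1-\alpha$ in each of these cases:*

1. *Unweighted Max-2-XOR or Max-2-SAT with random negations, on any graph of minimum degree at least $1/\delta$.*
2. *Independent couplings $J_{ij}\sim\mathcal N(0,S_{ij})$ with $\max_jS_{ij}\le\delta\sum_jS_{ij}$ for every $i$.*

The second case includes maximizing $x^\top Ay$ over sign vectors for a large Gaussian matrix of any aspect ratio.

Most of the proof concerns instances with a single scale. Put $S_{ij}=w_{ij}^2$ and $f_i=\sum_jv_{ij}^2$. Here we allow $\mathfrak b_i$ to contain further terms $v_{ij}\xi_{ij}$ with $j$ outside the graph. Call the instance *$(\beta,\delta)$-bounded* if
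$$f_i+\sum_jS_{ij}\le\beta^2,\qquad w_{ij}^2\le\delta,\qquad v_{ij}^2\le\delta\qquad\text{for all }i,j.$$

**Proposition 3.3.** *For every $\beta\ge1$ there are $\delta>0$ and an algorithm with work $O_\beta(N+|E|)$ such that $\mathbb E[\mathrm{OPT}-H(\sigma)]\le\mathsf KN$ on every $(\beta,\delta)$-bounded instance.*

The constant $\mathsf K$ does not depend on $\beta$, while the energy scale is $\beta N$.

## 4. Proof overview

Vertex $i$ receives a Parisi diffusion with magnetization martingale $M_i(t)$, variance $\Gamma_i(t)$ and mean susceptibility $\chi_i(t)$. Its order parameter jumps at times $q_{i,1}<\dots<q_{i,n}$. We choose these times so that
$$q_{i,l}\approx f_i+\sum_jS_{ij}\Gamma_j(q_{j,l})+\frac l{n+1}.$$
The last term keeps the times apart, which yields a stability inequality at every level.

If each vertex $j$ has run its diffusion to time $u_j$, its messages provide vertex $i$ with Brownian motion up to time $f_i+\sum_jS_{ij}\Gamma_j(u_j)$. Message passing can therefore climb through the levels if consecutive times are close. A long interval between them is an overlap gap. Sections 6 and 7 show that stability at both ends of a long interval is impossible, except at a small fraction of vertices.

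In Section 8 we show that the output energy and the optimum both equal $\sum_i\int\chi_i$ up to $\mathsf KN$. Section 9 decomposes a general graph into single-scale instances.

Constants $C,c>0$ depend only on $\beta$. Constants $C_*,c_*$ may also depend on a cutoff $\gamma_*$, and $C_n$ may also depend on $n$. We choose $\beta$ first, then $\gamma_*$ small, then $n$ large, and finally $\delta$ small.

## 5. Preliminaries

### 5.1 The Parisi diffusion

Fix an odd $n$, and put $\omega=1/(n+1)$ and $\gamma_l=l\omega$. A *profile* is a vector $q$ with $0=q_0<q_1<\dots<q_n$. Its $l$th *cell* is $[q_{l-1},q_l)$, of length $r_l$. Set $\gamma(t)=\gamma_l$ on this cell, and solve
$$\Phi_t+\tfrac12\Phi_{xx}+\tfrac12\gamma\Phi_x^2=0,\qquad\Phi(q_n,x)=\log2\cosh x.$$
Write $m=\Phi_x$ and $a=\Phi_{xx}$. The function $\Phi$ is even in $x$, with $|m|\le1$ and $0<a\le1$. Its higher spatial derivatives are bounded in terms of their order and an upper bound on $q_n$ [AC].

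Let $dX_t=\gamma m\,dt+dB_t$ with $X_0=0$, and define
$$M_t=m(t,X_t),\quad\Gamma(t)=\mathbb EM_t^2,\quad\chi(t)=\mathbb Ea(t,X_t),\quad\phi(q)=\Phi(0,0).$$
Put $p_l=\Gamma(q_l)$, $p_{n+1}=1$ and $\pi_l=p_l-p_{l-1}$. Itô's formula gives
$$dM=a\,dB,\qquad\Gamma'=\mathbb Ea^2,\qquad\Gamma''=\mathbb E[a_x^2-2\gamma a^3],\qquad\chi'=-\gamma\Gamma'.\tag{5.1}$$
Since $\chi(q_n)=1-p_n$, it follows that
$$\chi(q_l)=\sum_{k=l+1}^{n+1}\gamma_k\pi_k,\qquad \chi+\gamma\Gamma=\vartheta_l:=1-\omega\sum_{k=l}^np_k\quad\text{on cell }l.\tag{5.2}$$
Let $Q=\beta^2+1$. If $q_n\le Q$, then $|X_t|\le|B_t|+Q$, and therefore
$$c\le\chi^2\le\Gamma'\le1,\qquad|\Gamma''|\le C.\tag{5.3}$$

**Lemma 5.1** (Convexity). *The smooth function $\psi(q)=(q_n-2\phi(q))/\omega$ is convex, with $\nabla\psi=(p_1,\dots,p_n)$. Equivalently, $\phi$ is concave in the cell lengths, with $\partial\phi/\partial r_l=\vartheta_l/2$.*

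*Proof.* Lengthening cell $l$ changes $\phi$ at rate $\frac12\mathbb E[a+\gamma_lm^2]=\vartheta_l/2$. This gives both gradients.

Raising $q_k$, for $k<n$, lowers $\gamma$. By comparison for $m_t+\frac12m_{xx}+\gamma mm_x=0$ on $x\ge0$, it lowers $m$ there. Hence it lowers $|X_t|$ stochastically. For $l>k$ the function $m(q_l,\cdot)$ is unchanged, so $\partial p_l/\partial q_k\le0$.

Adding the same amount to all $q_k$ replaces the starting point $0$ by a random one. This raises $|X|$ stochastically, and with it every $p_l$. The Hessian of $\psi$ thus has nonpositive off-diagonal entries and nonnegative row sums, so it is positive semidefinite. ∎

### 5.2 Shape inequalities

Write the density of $X_t$ as $e^{\gamma\Phi-V}$. Inside a cell, define
$$g=\gamma m,\quad b=g_x,\quad z=-\frac{a_x}{2a},\quad y=z-g,\quad j=y_x,\quad h=zj-j_x.$$

**Lemma 5.2** ([Lop]). *For $x\ge0$ we have $j\ge0$, $h\ge0$, $V_{xx}\ge0$ and $V_{xxx}\le0$. Consequently the odd functions $y,z,V_x$ are nonnegative there.*

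*Proof.* The Feynman–Kac formula for the differentiated PDE shows that $a\asymp e^{-2|x|}$ and that its derivatives are $O(e^{-2|x|})$. So $z$ and its derivatives are bounded.

The function $e^{-V}$ is a multiple of the heat kernel on the first cell. It solves the heat equation inside each cell and is multiplied by $e^{-\omega\Phi}$ at each $q_l$. Writing it as a Brownian bridge expectation shows that $V-x^2/(2t)$ has bounded spatial derivatives of each positive order. These bounds justify the maximum principles here and the integrations by parts in Section 6.

With $\mathcal A=-\partial_t-\frac12\partial_{xx}-(g-2z)\partial_x$, differentiation gives
$$(\log a)_t=j-2zy,\quad\mathcal Az=2bz,\quad\mathcal Aj=-(b+2j)j,\quad\mathcal Ah=-(b+5j)h+3zj^2.\tag{5.4}$$
At time $q_n$ we have $(j,h)=\omega(a,3za)$, and crossing any $q_l$ backward adds this same expression. The maximum principle gives $j\ge0$, hence $z\ge0$ on $x\ge0$, and then $h\ge0$ there.

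With $\mathcal A'=\partial_t-\frac12\partial_{xx}+V_x\partial_x$, we have $\mathcal A'V_{xx}=-V_{xx}^2$ and $\mathcal A'V_{xxx}=-3V_{xx}V_{xxx}$. Crossing $q_l$ forward adds $\omega\Phi$ to $V$, which preserves both signs. ∎

## 6. Curvature estimates for the Parisi diffusion

### 6.1 A differential inequality

At a time inside a cell, let $\langle\cdot\rangle$ denote the average over $x$ with weight $\varrho=a^2e^{\gamma\Phi-V}$. Put $\varphi=4z^2-2b$, $\bar\varphi=\langle\varphi\rangle$ and $\bar j=\langle j\rangle$. By (5.1), $\bar\varphi=(\log\Gamma')'$.

**Proposition 6.1.** *Inside every cell,*
$$\bar\varphi'\ge\bar\varphi\,\bar j+\tfrac34\bar j^{\,2},\qquad\bar j\ge\max\{0,\ \bar\varphi+\tfrac23\gamma\sqrt{\Gamma'}\}.\tag{6.1}$$

*Proof.* Let $\lambda=-(\log\varrho)_x=3g+4y+V_x$, so that $\langle u_x\rangle=\langle\lambda u\rangle$. For odd functions $u,v$, define
$$[u,v]=\operatorname{Cov}\Big(\int_0^xu,\int_0^xv\Big),\qquad\mathcal Lu=(\lambda u-u_x)_x,$$
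with the covariance taken under $\langle\cdot\rangle$. Integration by parts gives $\langle uv\rangle=[\mathcal Lu,v]$. If $u,v\ge0$ on $x\ge0$, then $[u,v]\ge0$, because both integrals increase with $|x|$.

By Lemma 5.2, the function $h$ and the following odd functions are nonnegative on $x\ge0$:
$$\mathsf A=gb,\quad\mathsf B=yb,\quad\mathsf C=gj,\quad\mathsf D=yj,$$
$$\mathsf E=(gV_x)_x,\quad\mathsf F=(yV_x)_x,\quad\mathsf U=V_xV_{xx}-\tfrac12V_{xxx}.$$
Using $b_x=-2bz$ and $j_x=\mathsf C+\mathsf D-h$, we find
$$\begin{aligned}\mathcal Ly&=3\mathsf B+2\mathsf C+7\mathsf D+\mathsf F+h,&\mathcal Lg&=8\mathsf A+6\mathsf B+4\mathsf C+\mathsf E,\\ \mathcal LV_x&=3\mathsf E+4\mathsf F+2\mathsf U,&\varphi_x&=12\mathsf A+12\mathsf B+8\mathsf C+8\mathsf D.\end{aligned}\tag{6.2}$$

*The derivative of $\bar\varphi$.* The first identity in (5.4), together with $\gamma\Phi_t=-\frac12(b+g^2)$ and $V_t=\frac12(V_{xx}-V_x^2)$, gives
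$$\varphi_t=y\varphi_x+\varphi j+4zh,\qquad(\log\varrho)_t=(j-\lambda y)+\Theta,$$
where
$$\Theta=j-\tfrac12(z^2+b)+\tfrac12(y+V_x)^2-\tfrac12V_{xx},\qquad\Theta_x=\mathsf D+\mathsf F+\mathsf U-h.$$
Now $\bar\varphi'=\langle\varphi_t\rangle+\operatorname{Cov}(\varphi,(\log\varrho)_t)$ and $\operatorname{Cov}(\varphi,j-\lambda y)=-\langle y\varphi_x\rangle$. Hence $\bar\varphi'=\bar\varphi\bar j+\Pi$, with
$$\begin{aligned}\Pi&=[\varphi_x,j_x+\Theta_x]+4[\mathcal Lz,h]\\&=[\varphi_x,\mathsf C+2\mathsf D+\mathsf F+\mathsf U]+[8\mathsf A+12\mathsf B+8\mathsf C+12\mathsf D+4\mathsf E+4\mathsf F+4h,\,h].\end{aligned}\tag{6.3}$$

*A lower bound on $\Pi$.* We expand $\langle j^2\rangle$ in the same brackets. First,
$$\langle j^2\rangle=\langle y(\lambda j-j_x)\rangle=[\mathcal Ly,2\mathsf C+3\mathsf D+h]+[\mathcal LV_x,\mathsf D].$$
This contains $[\mathsf E,\mathsf D]$, which does not occur in (6.3). We eliminate it using $[\mathcal Lg,\mathsf D]=\langle gyj\rangle=[\mathcal Ly,\mathsf C]$. The result is
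$$\langle j^2\rangle=[\mathcal Ly,5\mathsf C+3\mathsf D+h]+[4\mathsf F+2\mathsf U-24\mathsf A-18\mathsf B-12\mathsf C,\ \mathsf D].$$
The table lists every bracket with a positive coefficient in this expression, and its coefficient in $\Pi$.

| Bracket | BC | CC | CD | DD | CF | DF | DU | B$h$ | C$h$ | D$h$ | F$h$ | $hh$ |
|---|---|---|---|---|---|---|---|---|---|---|---|---|
| $\langle j^2\rangle$ | 15 | 10 | 29 | 21 | 5 | 7 | 2 | 3 | 7 | 10 | 1 | 1 |
| $\Pi$ | 12 | 8 | 24 | 16 | 8 | 8 | 8 | 12 | 8 | 12 | 4 | 4 |

All other terms of $\Pi$ are nonnegative. Therefore $\Pi\ge\frac34\langle j^2\rangle\ge\frac34\bar j^{\,2}$.

*The bound on $\bar j$.* Since $z_x=j+b$ and $\langle z_x\rangle=\langle\lambda z\rangle$, we have $\bar j-\bar\varphi=\langle b-zg+zV_x\rangle$. Also $\langle b\rangle=\langle\lambda g\rangle\ge3\langle zg\rangle$. Thus
$$\bar j-\bar\varphi\ge\tfrac23\langle b\rangle=\tfrac23\gamma\,\mathbb Ea^3/\mathbb Ea^2\ge\tfrac23\gamma\sqrt{\Gamma'}.\qquad∎$$

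### 6.2 Average slope and endpoint slopes

Let $\mathcal W\subset\mathbb R^2$ consist of the vectors $(\rho+\nu,\rho-\nu)/\sqrt2$ with $\rho=\sqrt{1+\mu\nu^2}$, where $\mu=1/5$ for $\nu\ge0$ and $\mu=5$ for $\nu<0$. Then
$$uu'+vv'\ge1\qquad\text{for all }(u,v),(u',v')\in\mathcal W.\tag{6.4}$$
Indeed, the left side is $\rho\rho'+\nu\nu'$. If $\nu\nu'<0$, Cauchy–Schwarz gives $\rho\rho'\ge1+|\nu\nu'|$.

**Lemma 6.2.** *Suppose $q_n\le Q$. On an interval $[t_0,t_1]$, suppose that $\gamma\ge\gamma_*$ and that $\gamma$ varies by at most $\theta\le c_*$. Let $A=\Gamma'(t_0)$ and $B=\Gamma'(t_1)$, and let $\bar G$ be the average of $\Gamma'$ on the interval. There is $(u,v)\in\mathcal W$ with $u^2+v^2\le C$ and*
$$\bar G\Big(\frac{u^2}A+\frac{v^2}B\Big)\le1+C_*\theta-c_*\mathbf 1\{t_1-t_0\ge1\}.$$

*Proof.* By (6.1), $\bar j-\bar\varphi\ge c_*$. Hence, decreasing $c_*$ as needed,
$$\bar\varphi'+\tfrac12\bar\varphi^2\ge\tfrac12(\bar\varphi+\bar j)^2+\tfrac14\bar j^{\,2}\ge c_*.$$
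For $\bar\varphi\ge0$ we also have $\bar\varphi'-\frac53\bar\varphi^2\ge\frac1{12}\bar j^{\,2}\ge c_*$. By the preceding display, the lower bound $\bar\varphi'-\frac53\bar\varphi^2\ge c_*$ extends to $\bar\varphi\ge-c_*$.

Set $\zeta=-(\Gamma')^{1/2}$ if $A\ge B$, and $\zeta=(\Gamma')^{-5/3}$ otherwise. Let $\ell$ be the chord of $\zeta$. In the first case $\zeta''\le-c_*$ throughout each cell. In the second, $\ell'\le0$, and $\zeta''\le-c_*$ wherever $\zeta'\le c_*$.

By (5.1), the jumps of $\zeta'$ have total size at most $C\theta$. Let $\varkappa$ be the piecewise linear function with these slope jumps that vanishes at both endpoints. For small $c'>0$ and $\theta$, the function
$$\zeta-\varkappa-\ell-c'(t-t_0)(t_1-t)$$
is $C^1$, vanishes at the endpoints, and is strictly concave near each critical point. It is therefore nonnegative. Inverting $\zeta$ and integrating gives
$$\bar G\le x+C_*\theta-c_*\mathbf 1\{t_1-t_0\ge1\},\tag{6.5}$$
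where $x$ is the average slope that corresponds to $\zeta=\ell$.

If $A\ge B$, then $x=(A+\sqrt{AB}+B)/3$ and
$$AB+2x(A+B)-5x^2=\tfrac19(\sqrt A-\sqrt B)^4\ge0.$$
If $A<B$, put $s=(A/B)^{1/3}$. Then $x=\frac52A(1-s^2)/(1-s^5)$ and
$$5AB-x^2-2x(A+B)=\frac{5AB\,s^2(1-s)^2(4+7s+4s^2)}{4(1+s+s^2+s^3+s^4)^2}\ge0.$$

Put $P=x(A+B)/(2AB)$ and $D=x(B-A)/(2AB)$. These two inequalities say that $(P-1)(P+\mu)\le D^2$, with $\mu=1/5$ and $\mu=5$ respectively. Take $\rho>0$ and $\nu=-D\rho/(P+\mu)$, whose sign matches $\mu$ in the definition of $\mathcal W$. For $(u,v)=(\rho+\nu,\rho-\nu)/\sqrt2$,
$$0<x\Big(\frac{u^2}A+\frac{v^2}B\Big)=P(\rho^2+\nu^2)+2D\rho\nu\le\rho^2-\mu\nu^2.$$
Scale so that the right side is one. Then $(u,v)\in\mathcal W$, and (5.3) and (6.5) finish the proof. ∎

## 7. Parameter choices and implementation

Throughout Sections 7 and 8 the instance is $(\beta,\delta)$-bounded. Each vertex $i$ has a profile $q_i$ and the associated quantities $p_{i,l}$, $\Gamma_i$, and so on. We write $p_l=(p_{i,l})_i$ for vectors over the vertices, and $\Gamma(u)=(\Gamma_i(u_i))_i$.

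### 7.1 Computing the profiles

Define the residuals
$$R_{i,l}=f_i+\gamma_l+(Sp_l)_i-q_{i,l},\qquad\eta_i=\max_l|R_{i,l}|.\tag{7.1}$$

**Lemma 7.1.** *With work $C_n(N+|E|)$ one can find profiles with $r_{i,l}\ge\omega$, $q_{i,n}\le Q$ and $\sum_i\eta_i\le\omega^3N$.*

*Proof.* The flow $\dot q=R$ preserves the compact convex set defined by the first two conditions. Consider
$$\mathcal B=\sum_i\Big[\psi(q_i)+\sum_{l\le n}(f_i+\gamma_l-q_{i,l})p_{i,l}\Big]+\frac12\sum_{l\le n}p_l^\top Sp_l .$$
We have $\dot p_i=\nabla^2\psi(q_i)R_i$, and $0\preceq\nabla^2\psi\preceq C_nI$ by Lemma 5.1. Thus $\dot{\mathcal B}=\langle R,\dot p\rangle\ge\|\dot p\|^2/C_n$. Since $|\mathcal B|\le C_nN$, we get $\int_0^\infty\|\dot p\|^2\le C_nN$.

From $\dot R=-R+S\dot p$ and $\|S\|\le\beta^2$, it follows that $\int_0^\infty\|R\|^2\le C_nN$. So $\sum_i\eta_i\le\omega^3N/2$ at some time at most $C_n$.

The vector field is $C_n$-Lipschitz in the maximum norm. Euler's method therefore follows the flow to the required precision in $C_n$ steps. Each $p_{i,l}$ is a Gaussian integral of bounded dimension, needed only to fixed precision. We keep the iterate with the smallest residual. ∎

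### 7.2 Stability

Subtracting consecutive equations in (7.1) gives
$$f_i\mathbf 1_{l=1}+(S\pi_l)_i\le r_{i,l}+2\eta_i\le r_{i,l}(1+2\eta_i/\omega).\tag{7.2}$$
The inequality $2x_ix_j\le x_i^2\pi_{j,l}/\pi_{i,l}+x_j^2\pi_{i,l}/\pi_{j,l}$ then yields
$$x^\top Sx\le\sum_ix_i^2\,\frac{r_{i,l}}{\pi_{i,l}}\,(1+2\eta_i/\omega).\tag{7.3}$$
The ratio $\pi_{i,l}/r_{i,l}$ is the average of $\Gamma_i'$ on cell $l$. By (5.3), whenever $\|x\|_\infty\le C$,
$$x^\top Sx\le\sum_i\frac{x_i^2}{\Gamma_i'(q_{i,l})}+C\sum_ir_{i,l}+C\omega^2N.\tag{7.4}$$

Let $l_1=(n+1)/2$. By (5.2), $\Gamma_i'\ge\chi_i^2\ge\frac14(1-p_{i,l_1})^2$ on cell $l_1$. So (7.3) gives
$$(\mathbf 1-p_{l_1})^\top S(\mathbf 1-p_{l_1})\le5N.\tag{7.5}$$
Among the levels with $\gamma_l\in[2\gamma_*,3\gamma_*]$, choose $l_0$ minimizing $\sum_ir_{i,l}$. Then
$$\sum_ir_{i,l_0}\le C\omega N/\gamma_*.\tag{7.6}$$

### 7.3 Absence of gaps

Put $r_i^*=\max_{l_0<l\le l_1}r_{i,l}$.

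**Lemma 7.2.** *At most $C_*N/\sqrt n$ vertices have $r_i^*\ge1$. In particular, $\sum_ir_i^*\le2N$ for large $n$.*

*Proof.* Let $L=\lfloor\sqrt n\rfloor$. Consider a pair of levels $l_0-L\le k<l\le l_1+L$ with $l-k\le2L$. Put $e_i=q_{i,l}-q_{i,k}$ and $x_i=p_{i,l}-p_{i,k}$. By (7.1),
$$x^\top Sx\ge\sum_ix_i(e_i-2L\omega-2\eta_i).$$

Apply Lemma 6.2 to $[q_{i,k},q_{i,l}]$, with $\theta=2L\omega$ and $\bar G=x_i/e_i$, to obtain $(u_i,v_i)$. Since $S_{ij}x_ix_j\ge0$, (6.4) gives
$$x^\top Sx\le(xu)^\top S(xu)+(xv)^\top S(xv),$$
where products are coordinatewise. We bound the first term by (7.4) at level $k$ and the second by (7.4) at level $l$:
$$x^\top Sx\le\sum_ix_ie_i\big(1+C_*L\omega-c_*\mathbf 1\{e_i\ge1\}\big)+C\sum_i(r_{i,k}+r_{i,l})+C\omega^2N.$$
Comparing the two bounds and using $x_i\ge ce_i$, we obtain
$$\#\{i:e_i\ge1\}\le C_*\sum_i(L\omega x_i+r_{i,k}+r_{i,l}+\omega^2).$$

Sum over the pairs $(k,l)$. A vertex with $r_i^*\ge1$ is counted at least $L^2$ times on the left. The right side sums to at most $C_*N(L^3\omega+L)$. Divide by $L^2$. ∎

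### 7.4 The schedule

The low levels may contain a long cell, because of the external field. We cross them by the monotone iteration
$$u^0=0,\qquad u^{k+1}=\min\{q_{l_0},\ f+2+S\Gamma(u^k)\},$$
with the minimum taken coordinatewise.

**Lemma 7.3.** *If $\gamma_*$ is small and then $n$ is large, $\sum_i(q_{i,l_0}-u_i^n)\le N$.*

*Proof.* Choose $k<n$ with $\sum_i(u_i^{k+1}-u_i^k)\le QN/n$. Put $e=q_{l_0}-u^{k+1}\ge0$ and $x_i=\Gamma_i'(q_{i,l_0})e_i$. Before time $q_{i,l_0}$, (5.1) gives $\Gamma_i''\ge-6\gamma_*$. Hence
$$\Gamma(q_{l_0})-\Gamma(u^k)\le x+C\gamma_*+(u^{k+1}-u^k).$$
Wherever $e_i>0$, (7.1) therefore implies
$$e_i+1\le(Sx)_i+C\gamma_*+\big(S(u^{k+1}-u^k)\big)_i+\eta_i.$$
Multiply by $x_i$ and sum. By (7.4) and (7.6), $x^\top Sx\le\sum_ix_ie_i+C\omega N/\gamma_*$. This leaves $\sum_ix_i\le C(\gamma_*+\omega/\gamma_*)N$. Finally, $q_{i,l_0}-u_i^n\le e_i\le Cx_i$. ∎

Extend the sequence $u^0,\dots,u^n$ by $q_{l_0},q_{l_0+1},\dots,q_{l_1}$, and call the result $u^0\le\dots\le u^K$. Define the *delay* of vertex $i$ by
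$$\Delta_i=\max_{1\le k\le K}\big(u_i^k-f_i-(S\Gamma(u^{k-1}))_i\big)_+ .$$
By construction and (7.1), $\Delta_i\le2+(q_{i,l_0}-u_i^n)+r_i^*+\eta_i$. Lemmas 7.2 and 7.3 give
$$\sum_i\Delta_i\le6N.\tag{7.7}$$

## 8. Finite-dimensional analysis

### 8.1 The output energy

A family of *rules* consists of random functions $F_{i,k}(z_0,\dots,z_{k-1})$, $1\le k\le K$, independent over $i$. Set $F_{i,0}=0$ and $\nabla F_{i,k}=F_{i,k}-F_{i,k-1}$.

Its *Gaussian recursion* consists of centered Gaussian vectors $Z_i=(Z_{i,0},\dots,Z_{i,K})$, independent of the rules. The coordinate $Z_{i,0}$ has variance $f_i$ and is independent of the others, and
$$\mathbb EZ_{i,k}Z_{i,k'}=\sum_jS_{ij}\,\mathbb E[\nabla F_{j,k}(Z_j)\nabla F_{j,k'}(Z_j)]\qquad(k,k'\ge1).$$
The *value* of the rules is $\sum_i\mathbb E\big[F_{i,K}(Z_i)\sum_{k=0}^KZ_{i,k}\big]$.

We choose rules that run the Parisi diffusion after a private head start. Let $\tau_{i,k}=\Delta_i+f_i+(S\Gamma(u^k))_i$. Vertex $i$ draws a private Brownian path. On the consecutive intervals with endpoints $\Delta_i,\tau_{i,0},\tau_{i,1},\dots$, it adds constant drifts so that the increments become $z_0,z_1,\dots$, ignoring intervals of length zero. It drives its diffusion with this path and sets $F_{i,k}=M_i(u_i^k)$.

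Since $u_i^k\le\tau_{i,k-1}$, this rule uses only $z_0,\dots,z_{k-1}$. It is bounded by one and is $C_n$-Lipschitz by Grönwall's inequality.

By induction on $k$, the coordinates of $Z_i$ are independent, with variances equal to the interval lengths. Indeed, if this holds before step $k$, the modified paths are Brownian up to time $\tau_{i,k-1}$. Then $\nabla F_{j,1},\dots,\nabla F_{j,k}$ are martingale increments with the prescribed variances. Since $dM=a\,dB$ and $\chi\le1$, (7.7) shows that the value is at least
$$\sum_i\Big(\int_0^{q_{i,l_1}}\chi_i-\Delta_i\Big)\ge\mathcal E-6N,\qquad\mathcal E:=\sum_i\int_0^{q_{i,l_1}}\chi_i(t)\,dt.\tag{8.1}$$
The same induction shows that small errors in the times $u,\tau$ change the value per vertex by a uniformly small amount. It therefore suffices to compute them to fixed precision.

**Lemma 8.1.** *For small $\delta$, an algorithm with work $C_n(N+|E|)$ returns spins with $\mathbb EH(\sigma)\ge\mathcal E-7N$.*

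*Proof.* *Polynomial rules.* Fix an integer $s$ and then a small $\theta>0$. Polynomials are dense in the supremum norm with weight $e^{-\theta|z|^2}$. Functions bounded by one with a given Lipschitz constant form a compact set in that norm.

Each vertex can thus select polynomials $P_{i,k}$ from a fixed finite list with two properties. First, $|P_{i,k}|\le1+\theta e^{\theta|z|^2}$ always. Second, $|P_{i,k}-F_{i,k}|\le\theta e^{\theta|z|^2}$ with probability at least $1-\theta$. The selection needs only an Euler approximation of the diffusion on a fixed grid.

Gaussian expectations of bounded Lipschitz functions are uniformly continuous in the covariance. By induction on $k$, the Gaussian recursion of $P$ converges to that of $F$ as $\theta\to0$, uniformly over instances and vertices. Choose $\theta$ so that the value changes by at most $N/4$ and $\mathbb EP_{i,K}(Z_i)^{4s}\le2$.

*The iteration.* Compute the nonbacktracking messages
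$$Y_{i\to j,0}=\mathfrak b_i,\qquad Y_{i\to j,k}=\sum_{\ell\ne j}J_{i\ell}\,\nabla P_{\ell,k}(Y_{\ell\to i}).$$
Define $Y_i$ in the same way without omitting $j$, and set $x_i=P_{i,K}(Y_i)$. Each round has linear cost, since $Y_{i\to j}$ and $Y_i$ differ by one term. Clip $x$ to $\bar x\in[-1,1]^N$ and draw independent spins with means $\bar x_i$. Then $\mathbb EH(\sigma)=\mathbb EH(\bar x)$.

*Comparison with a tree.* In the next two steps, implied constants may depend on everything chosen before $\delta$. We compare $\mathbb Ex_i^{4s}$, $\mathbb E\mathfrak b_ix_i$ and $\mathbb Ex_i\sum_jJ_{ij}x_j$ with the same quantities on the universal covering tree. On the tree, all couplings, fields and rules are taken to be independent copies.

Expand each quantity in monomials. A monomial is a product of rule coefficients, powers $J_e^{m_e}$ and powers $\mathfrak b_\ell^{n_\ell}$ over a connected subgraph of bounded size containing $i$. If this subgraph is a tree and all $m_e$ are even, it lifts isomorphically and the two expectations agree.

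For the other monomials, use $|\mathbb E[\mathfrak b_\ell^{n_\ell}\prod_{j\in O}\xi_{\ell j}]|=O(\prod_{j\in O}|v_{\ell j}|)$. In both models the expectation is bounded by a constant times a product of edge weights. The weight is $S_{\ell j}$ if $m_{\ell j}$ is even and $|w_{\ell j}v_{\ell j}v_{j\ell}|$ if it is odd. These weights are at most $\delta$, with row sums at most $\beta^2$ and $\beta^2\sqrt\delta$ respectively. Summing along a spanning tree shows that monomials with a cycle or an odd edge contribute $O(\sqrt\delta)$ in total.

*Energy on the tree.* Here the summands of $Y_i$ are independent and centered, so its cumulants of order at least three are $O(\sqrt\delta)$. By induction, each fixed moment of $Y_i$ and $Y_{i\to j}$ is within $O(\sqrt\delta)$ of the corresponding moment of $Z_i$.

The coupling $J_{ij}$ and the two subtrees it joins are independent. Taylor expansion in $J_{ij}$ gives
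$$\mathbb E[J_{ij}x_ix_j]=S_{ij}\sum_{k\ge1}\Big(\mathbb E[\partial_kP_{i,K}]\,\mathbb E[P_{j,K}\nabla P_{j,k}]+(i\leftrightarrow j)\Big)+O(S_{ij}\sqrt\delta).$$
Sum over edges and integrate by parts in the Gaussian recursion. The main terms become $\sum_i\mathbb E[P_{i,K}\sum_{k\ge1}Z_{i,k}]$, and the fields supply the term $k=0$. So $\mathbb EH(x)$ is within $O(\sqrt\delta N)$ of the value of $P$.

*Clipping.* Let $|u|_4=(N^{-1}\sum_iu_i^4)^{1/4}$, and let $\Lambda$ be the supremum of $|u^\top Jv|+|\mathfrak b^\top u|$ over $|u|_4,|v|_4\le1$. For fixed $u,v$, both terms are subgaussian with variance parameter $\mathsf K\beta^2N$. A $1/4$-net with at most $9^N$ points gives $\mathbb E\Lambda^2\le\mathsf K\beta^2N^2$.

Since $|x_i-\bar x_i|\le|x_i|^s/s$, we have $\mathbb E|x-\bar x|_4^4\le3/s^4$ for small $\delta$. Therefore
$$\mathbb E|H(x)-H(\bar x)|\le\mathbb E\big[\Lambda\,|x-\bar x|_4(2+|x-\bar x|_4)\big]\le\mathsf K\beta N/s.$$
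Take $s$ to be a large multiple of $\beta$ and apply (8.1). ∎

### 8.2 Comparison with the optimum

Put $\Xi=\frac14\sum_{i,j}S_{ij}\big(1-\omega\sum_{l\le n}p_{i,l}p_{j,l}\big)$.

**Lemma 8.2.** *If $\omega\beta^2\le1/2$ and $\delta$ is small, then*
$$\mathbb E\,\mathrm{OPT}\le\sum_i\Big[\phi(q_i)-\frac12\sum_l\vartheta_{i,l}r_{i,l}+\frac12f_i\vartheta_{i,1}\Big]+\Xi+4N.\tag{8.2}$$

*Proof.* We bound $\mathrm{OPT}$ by $\log\sum_\sigma e^{H(\sigma)}$, whose third derivatives in the coefficients are bounded. The triples $(J_{ij},v_{ij}\xi_{ij},v_{ji}\xi_{ji})$ are independent and have centered, uncorrelated coordinates. Replacing them and any remaining linear terms, one at a time, by Gaussians of the same covariance changes the expectation by at most $\mathsf K\beta^2\sqrt\delta N\le N$.

*An interpolating free energy.* Let $J_{ij}\sim\mathcal N(0,tS_{ij})$, and let $\zeta_{i,l}$ be independent standard Gaussians. For parameters $s_{i,l}>0$, define
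$$\Psi_n=\log\sum_\sigma\exp\Big(\sum_{i<j}J_{ij}\sigma_i\sigma_j+\sum_{i,l}s_{i,l}\zeta_{i,l}\sigma_i\Big),$$
$$\Psi_{l-1}=\gamma_l^{-1}\log\mathbb E_{\zeta_l}e^{\gamma_l\Psi_l},\qquad\mathcal F(t,s)=\omega^{-1}\log\mathbb E_Je^{\omega\Psi_0}.$$
By Jensen's inequality, the expected Gaussian log-partition function is at most $\mathcal F(1,s^0)$, where $(s^0_{i,l})^2=\omega+f_i\mathbf 1_{l=1}$.

For the rest of this proof, $\mathbb E$ refers to the law that draws $J,\zeta_1,\dots,\zeta_n,\sigma$ successively with these exponential tilts. Let $\mathbb E_l$ condition on $J,\zeta_1,\dots,\zeta_l$. Put $M_{i,l}=\mathbb E_l\sigma_i$, $M_{i,n+1}=\sigma_i$ and $\hat p_{i,l}=\mathbb EM_{i,l}^2$, with increments $\hat\pi_{i,l}$.

If the exponent contains a term $\lambda Y$, differentiating the recursion shows that $\partial_\lambda\mathcal F=\mathbb EY$. It also shows that $\partial_\lambda^2\mathcal F$ is the sum of the variances of the martingale increments of $Y$, each multiplied by its tilt exponent. Hence
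$$\partial_\lambda^2\mathcal F\ge\omega\operatorname{Var}Y,\tag{8.3}$$
and the same holds conditionally at each level. Gaussian integration by parts with these formulas gives
$$\mathbb E_{l-1}[\sigma_i\zeta_{i,l}]=s_{i,l}(1-\omega T_{i,l}),\qquad T_{i,l}=\mathbb E_{l-1}\sum_{k=l}^nM_{i,k}^2,\tag{8.4}$$
$$\partial_t\mathcal F=\frac14\sum_{i,j}S_{ij}\Big(1-\omega\sum_{l=1}^n\mathbb E(\mathbb E_l\sigma_i\sigma_j)^2\Big).\tag{8.5}$$

*A contact point.* Over $t\in[0,1]$ and positive $s$, maximize
$$\mathcal F(t,s)-\sum_{i,l}\Big(\frac12\vartheta_{i,l}s_{i,l}^2+\frac{\omega^2}{s_{i,l}^2}\Big)-t(\Xi+N).\tag{8.6}$$
A maximizer exists, because $\mathcal F-\frac12\sum\gamma_ls_{i,l}^2$ is bounded above and $\vartheta_{i,l}>\gamma_l$.

We claim that the maximizer has $t=0$. At $t=0$, $\mathcal F$ is a sum of copies of $\phi$ with cell lengths $s_{i,l}^2$. Lemma 5.1 then bounds (8.6) by $\sum_i[\phi(q_i)-\frac12\sum_l\vartheta_{i,l}r_{i,l}]$. Evaluating (8.6) at $(1,s^0)$ proves (8.2).

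Suppose instead that $t>0$, so that $\partial_t\mathcal F\ge\Xi+N$. By (8.4), stationarity in $s$ reads
$$\frac\omega2\sum_{k=l}^n(\hat p_{i,k}-p_{i,k})=\frac{\omega^2}{s_{i,l}^4}.\tag{8.7}$$
In particular, $s_{i,l}^4\ge2\omega^2$. The second-order condition now gives $\nabla_s^2\mathcal F\preceq4I$. By (8.3), the vector $(\sigma_i\zeta_{i,l})_i$ has covariance matrix at most $4I/\omega$.

*Concentration of squared magnetizations.* Conditional expectation decreases covariance matrices. So (8.4) shows that each $T_l$ has covariance at most $C_nI$. The same holds for $A_{i,l}=\mathbb E_lM_{i,l+1}^2$, because $A_n=\mathbf 1$ and $A_l=T_{l+1}-\mathbb E_lT_{l+2}$ for $l<n$, with $T_{n+1}=0$.

Moreover, $A_{i,l}-M_{i,l}^2$ is nonnegative with mean $\hat\pi_{i,l+1}$. Since $\|S\|_{\rm F}\le\beta\sqrt{\delta N}$,
$$\sum_{i,j}S_{ij}\mathbb E[M_{i,l}^2M_{j,l}^2]\ge\hat p_l^\top S\hat p_l-2\beta^2\sum_i\hat\pi_{i,l+1}-C_n\sqrt\delta N.\tag{8.8}$$

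*Conditional covariances.* For $l<n$, reveal $\zeta_{l+1}$ along a Brownian path indexed by $\tau\in[0,1]$. Let $\Psi_\tau$ and $\Sigma_\tau$ be the intermediate value of the recursion and the conditional covariance of $\sigma$. Under the tilted law, the conditional mean of $\sigma$ is a martingale with diffusion matrix $\nabla^2\Psi_\tau\operatorname{diag}(s_{l+1})$, where derivatives are taken in the fields. By (8.3), $\nabla^2\Psi_\tau\succeq\omega\Sigma_\tau$. Thus
$$N\ge\sum_i\hat\pi_{i,l+1}\ge\omega^3\int_0^1\mathbb E\|\Sigma_\tau\|_{\rm F}^2\,d\tau.$$
Choose $\tau$ with $\mathbb E\|\Sigma_\tau\|_{\rm F}^2\le N/\omega^3$. The law of total covariance and Cauchy–Schwarz give
$$\sum_{i,j}S_{ij}\mathbb E|\mathbb E_l\sigma_i\sigma_j-M_{i,l}M_{j,l}|\le\beta^2\sum_i\hat\pi_{i,l+1}+C_n\sqrt\delta N.\tag{8.9}$$
For $l=n$, this follows from Cauchy–Schwarz alone.

*Conclusion.* The sequences $p_i$ and $\hat p_i$ are nonnegative and nondecreasing. By (8.7), the tail sums of $\hat p_i$ dominate those of $p_i$. Summation by parts gives
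$$\sum_l\hat p_{i,l}\hat p_{j,l}\ge\sum_lp_{i,l}\hat p_{j,l}\ge\sum_lp_{i,l}p_{j,l}.$$
Insert this, (8.8) and (8.9) into (8.5). We obtain $\partial_t\mathcal F\le\Xi+(\omega\beta^2+C_n\sqrt\delta)N<\Xi+N$, a contradiction. ∎

### 8.3 Proof of Proposition 3.3

By Lemmas 8.1 and 8.2, it suffices to bound the right side of (8.2) by $\mathcal E+\mathsf KN$. Let $\mathcal I=\sum_i\int_0^{q_{i,n}}\chi_i$.

Itô's formula gives $\phi=\mathbb E\log2\cosh X_{q_n}-\frac12\int\gamma\Gamma$ and $\mathbb E[X_{q_n}M_{q_n}]=\int(\chi+\gamma\Gamma)$. We also have $\log2\cosh x\le x\tanh x+\log2$. With (5.2), these imply
$$\sum_i\Big[\phi(q_i)-\frac12\sum_l\vartheta_{i,l}r_{i,l}\Big]\le\frac12\mathcal I+N.$$

Next, summation by parts and (5.2) give
$$\Xi=\frac14\sum_{k,l\le n+1}\gamma_{\max(k,l)}\,\pi_k^\top S\pi_l=\frac12\sum_{i,\,l\le n}\chi_i(q_{i,l})(S\pi_l)_i+\frac14\sum_{l\le n+1}\gamma_l\,\pi_l^\top S\pi_l.$$
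The function $\chi_i$ decreases, and $\vartheta_{i,1}\le\chi_i(q_{i,1})+\omega$. By (7.2), the first term on the right plus $\frac12\sum_if_i\vartheta_{i,1}$ is at most $\frac12\mathcal I+N$.

We split the sum $\sum_l\gamma_l\pi_l^\top S\pi_l$ into three ranges.

- Levels $l\le l_0$ contribute at most $3\gamma_*\beta^2N\le N$.
- Levels $l_0<l\le l_1$ contribute at most $\sum_i(r_i^*+2\eta_i)\le3N$, by (7.2) and Lemma 7.2.
- Levels $l>l_1$ contribute at most $5N$, by (7.5).

So $\mathbb E\,\mathrm{OPT}\le\mathcal I+\mathsf KN$. Finally, (5.2), (7.1) and (7.5) give
$$\mathcal I-\mathcal E\le\sum_i(1-p_{i,l_1})(q_{i,n}-q_{i,l_1})\le7N.\qquad∎$$

## 9. The relative guarantee and complete work bound

*Proof of Theorem 3.1.* Discard vertices with $d_i=0$. Fix a large integer $R$, put $\beta=R^{2R+1}$, and take $\delta$ from Proposition 3.3.

*Separating scales.* Group the vertices by $\lfloor\log d_i/\log R^4\rfloor$. Some residue of this index modulo $R$ carries at most $W/R$ of the sum $\sum_i\sqrt{d_i}$. Let $V_0$ contain the vertices with that residue and those with $\beta^2\kappa_i^2>\delta d_i$. Then
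$$\sum_{i\in V_0}\sqrt{d_i}\le\frac WR+\frac\beta{\sqrt\delta}\sum_i\kappa_i.\tag{9.1}$$
The remaining vertices form classes $V_1,V_2,\dots$, in decreasing order of $d_i$. Within a class these values differ by a factor at most $R^{4R}$. Between classes they differ by a factor at least $R^4$.

*The algorithm.* Set the spins of $V_0$ to $+1$, and process the other classes in order. Let $H_a$ collect the monomials of $H$ whose last vertex lies in $V_a$.

Condition on the signs $\xi_{ji}$ and the outputs $\sigma_j$ at all earlier vertices $j$. The signs $\xi_{ij}$ with $i\in V_a$ have not been used. So $H_a$ is an instance of (2.1), in which an earlier neighbor $j$ contributes the linear coefficient $v_{ij}+w_{ij}\xi_{ji}\sigma_j$. After multiplication by $\beta/\sqrt{2\max_{V_a}d_i}$, it is $(\beta,\delta)$-bounded. We apply Proposition 3.3 to it. Including the sorting of the vertices, the total work is $O_R(|E|+N\log N)$.

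For $\tau\in\{-1,1\}^N$, let $Y_a(\tau)$ be the maximum of $H_a$ over the spins of $V_a$ when the earlier spins equal $\tau$. Put $Y_0=H_0$ and $Y=\sum_{a\ge0}Y_a$. Then $\mathrm{OPT}\le\max Y$, and Proposition 3.3 gives
$$\mathbb EH(\sigma)\ge\mathbb EY(\sigma)-\mathsf KW/R.\tag{9.2}$$

*The earlier spins have little effect.* Put $c_j=d_j$ for $j\in V_0$. For other $j$, let $c_j$ be the sum of $w_{ij}^2$ over $i$ in later classes.

Suppose $\tau$ and $\tau'$ differ on a set $T$. For $a\ge1$, replacing $\tau$ by $\tau'$ in $Y_a$ is the same as flipping the signs $\xi_{ji}$ with $j\in T$ earlier and $i\in V_a$. These signs enter no later $Y_{a'}$. Given all other signs, $Y_a(\tau)-Y_a(\tau')$ is centered and has bounded differences $4|w_{ij}|$ in them.

We apply the bounded differences inequality to $a=1,2,\dots$ in turn, and Hoeffding's inequality to $Y_0$. This shows that $Y(\tau)-Y(\tau')$ is subgaussian with variance parameter $\mathsf K\sum_{j\in T}c_j$.

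Talagrand's comparison inequality [Ver, Section 8.6] states that if the subgaussian increments of a centered process are dominated by the $L^2$ increments of a centered Gaussian process, then their expected suprema satisfy the same domination, up to a universal factor. Comparing $\pm(Y-\mathbb EY)$ with $\sum_j\sqrt{c_j}\,g_j\tau_j$, for standard Gaussians $g_j$, gives
$$\mathbb E[\max Y-\min Y]\le\mathsf K\sum_j\sqrt{c_j}.\tag{9.3}$$

By the separation of the classes,
$$\sum_{j\notin V_0}\frac{c_j}{\sqrt{d_j}}\le R^{-2}\sum_{i,j}\frac{w_{ij}^2}{\sqrt{d_i}}\le\frac W{R^2}.$$
Cauchy–Schwarz then gives $\sum_{j\notin V_0}\sqrt{c_j}\le W/R$. Together with (9.1)–(9.3), this proves the first assertion when $R\ge\mathsf K/\varepsilon$.

*The size of the optimum.* Write $H=H^{(2)}+H^{(1)}$ for the quadratic and linear parts. Averaging over $\pm\sigma$ gives $\mathrm{OPT}\ge\max H^{(2)}$. Since $H^{(2)}$ has a symmetric law, we also have $\mathbb E\max H^{(1)}\le2\,\mathbb E\,\mathrm{OPT}$.

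Now $\max H^{(1)}=\sum_i|\mathfrak b_i|$. For $H^{(2)}$, fix a uniformly random subset of the spins to $+1$, and align each remaining spin with its field from that subset. By Jensen's inequality, this gives $\mathbb E\max H^{(2)}\ge\frac14\sum_i\mathbb E|\sum_jJ_{ij}|$. Khintchine's inequality yields $W\le\mathsf K\,\mathbb E\,\mathrm{OPT}$. ∎

*Proof of Corollary 3.2.* In the first case, $\kappa_i\le2\sqrt{\delta d_i}$. In the second, condition on the magnitudes $|J_{ij}|$ and put $D_i=\sum_jS_{ij}$. Then
$$\mathbb E\kappa_i\le\Big(\sum_j\mathbb EJ_{ij}^4\Big)^{1/4}\le(3\delta)^{1/4}\sqrt{D_i},\qquad\mathbb E\sqrt{d_i}\ge\sqrt{2D_i/\pi}.$$
In both cases, Theorem 3.1 with small accuracy and then small $\delta$ gives $\mathbb E[\mathrm{OPT}-H(\sigma)]\le\varepsilon\alpha\,\mathbb E\,\mathrm{OPT}$. The deficit is nonnegative, so Markov's inequality applies. ∎

## 10. Open questions

**Polynomial dependence on accuracy.** Can $C_\varepsilon$ be made polynomial in $1/\varepsilon$, as in [HCKO] for the complete graph? This would require replacements for the tree expansion in Lemma 8.1 and for the lower bound in (5.3).

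**Small degrees.** Can the additive term be removed, for example for Gaussian couplings on every graph? When one edge dominates a vertex, its field is far from Gaussian and Lemma 5.2 no longer applies.

**Other spins.** Which vector or quantum spins satisfy an analogue of Proposition 6.1?

## References

[ABHKS] S. Arora, E. Berger, E. Hazan, G. Kindler and M. Safra. On non-approximability for quadratic programs. FOCS 2005.

[AC] A. Auffinger and W.-K. Chen. On properties of Parisi measures. *Probab. Theory Related Fields*, 2015.

[AMS] A. El Alaoui, A. Montanari and M. Sellke. Optimization of mean-field spin glasses. *Ann. Probab.*, 2021.

[AMS2] A. El Alaoui, A. Montanari and M. Sellke. Local algorithms for Maximum Cut and Minimum Bisection on locally treelike regular graphs of large degree. arXiv:2111.06813.

[BLM] M. Bayati, M. Lelarge and A. Montanari. Universality in polytope phase transitions and message passing algorithms. *Ann. Appl. Probab.*, 2015.

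[BM] J. Boursier and J.-C. Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350.

[CGPR] W.-K. Chen, D. Gamarnik, D. Panchenko and M. Rahman. Suboptimality of local algorithms for a class of max-cut problems. *Ann. Probab.*, 2019.

[Che] H.-B. Chen. FRSB in the SK spin glass: convergence to full-interval support at zero temperature. arXiv:2607.18032.

[CIM] H.-B. Chen, V. Issa and J.-C. Mourrat. Free energy of non-convex multi-species spin glasses with centered Ising spins. arXiv:2606.16636.

[EA] The Edwards–Anderson model in large dimension. arXiv:2612.39737.

[Hac] W. Hachem. The SK model with a sparse variance profile: free energy and AMP-based magnetization estimation at high temperature. arXiv:2604.25535.

[HCKO] D. Herman, S. Chakrabarti, J. L. Kim and G. Ozgul. A fully polynomial approximation algorithm for the Sherrington–Kirkpatrick model. arXiv:2611.05446.

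[HS] B. Huang and M. Sellke. Optimization algorithms for multi-species spherical spin glasses. arXiv:2308.09672.

[Lop] P. Lopatto. Full replica symmetry breaking in the Sherrington–Kirkpatrick model. arXiv:2607.11756.

[Mon] A. Montanari. Optimization of the Sherrington–Kirkpatrick Hamiltonian. FOCS 2019.

[Mou] J.-C. Mourrat. Nonconvex interactions in mean-field spin glass models. *Probab. Math. Phys.*, 2021.

[Sel] M. Sellke. Optimizing mean field spin glasses with external field. *Electron. J. Probab.*, 2024.

[Ver] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
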